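\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Gl}{\operatorname{GL}}
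\newcommand{\Sl}{\operatorname{SL}}
\newcommand{\Orm}{\operatorname{O}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title{Surface group representations from simple closed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bridgeman, Canary and Labourie proved that a Hitchin representation of a closed surface of genus at least $3$ can be recovered from the traces, or from the lengths, of the simple closed curves.
We prove simple trace rigidity with no hypothesis on the representation when the genus is large: for $g\geq 3n^2$, the character of every $n$-dimensional representation is determined by its values on non-separating simple closed curves.
Some lower bound growing with $n$ is necessary.
In the same range, these traces give local coordinates at every irreducible point of the character varieties of the classical groups.
We also obtain simple length rigidity for all strongly irreducible projective Anosov representations in large genus.
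Finally, we show that simple traces generate the function field of the $\mathrm{SL}_n$-character variety for all $n$ and all $g\geq 3$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{S:Intro}

Let $\Sigma$ be a compact connected oriented surface of genus $g$, with fundamental group $\pi$.
A semisimple representation $\rho:\pi\to\Gl_n(\CC)$ is determined up to conjugation by the numbers $\tr\rho(\gamma)$, $\gamma\in\pi$.
Among these, the traces of \emph{simple} closed curves play a special role.
They are permuted by the mapping class group with finitely many orbits, and their Hamiltonian flows are the twist flows of Goldman \cite{Go86}.
This leads to the problem of \emph{simple trace rigidity}: do the simple closed curves suffice to recover $\rho$?
Replacing traces by spectral radii, one gets the problem of \emph{simple length rigidity}.

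For $\Sl_2$, the traces of simple closed curves generate the ring of functions on the character variety, see Goldman and Xia \cite{GX}.
Simple length rigidity is classical for Fuchsian representations, and it is due to Bridgeman and Canary \cite{BC} for Kleinian surface groups.
In higher rank there is no trace identity which removes self-intersections.
The closest earlier work is that of Bridgeman, Canary and Labourie \cite{BCL}.
They proved both forms of rigidity, and their infinitesimal versions, for Hitchin representations of closed surfaces of genus at least $3$.
Their argument depends on the simple spectrum and the positivity enjoyed by these representations.
For general irreducible projective Anosov representations, the rigidity theorem of \cite{BCLS} uses the lengths of all closed curves.
In the opposite direction, the examples of Koberda and Santharoubane \cite{KS} and of Malestein and Putman \cite{MP} show that simple closed curves can miss a great deal of information about a representation of large dimension.

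\medskip

Our first aim is to prove that no linear information is missed once the genus is large compared with the dimension.
Write $\mathcal{S}\subset\pi$ for the set of elements which are freely homotopic to a non-separating simple closed curve.

\begin{thm} \label{Thm:Span}
Let $A$ be an algebra of finite dimension $d$ over a field, and let $\rho:\pi\to A^\times$ be a homomorphism whose image spans $A$.
If $2g\geq 3d$, then $\rho(\mathcal{S})$ spans $A$.
\end{thm}

The representation may be reducible, non-faithful or of finite image.
We deduce simple trace rigidity at all points of the character variety.

\begin{thm} \label{Thm:Trace}
Assume that $g\geq 3n^2$, and let $\rho_1,\rho_2:\pi\to\Gl_n(\CC)$ satisfy $\tr\rho_1(\gamma)=\tr\rho_2(\gamma)$ for all $\gamma\in\mathcal{S}$.
Then this equality holds for all $\gamma\in\pi$.
In particular, $\rho_1$ and $\rho_2$ are conjugate if they are semisimple.
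\end{thm}

The infinitesimal version is Theorem~\ref{Thm:Inf}.
It also covers the orthogonal and symplectic groups, and it implies that twist flows act transitively on the components of the irreducible locus.
The conclusion of Theorem~\ref{Thm:Trace} is false for closed surfaces when $n\geq 4^g$, see Example~\ref{Ex:Fail}.
A range in which the genus is quadratic in the rank also occurs in the work of Landesman and Litt \cite{LL} on finite mapping class group orbits.
Their methods are Hodge-theoretic and we do not use them.

Our second aim concerns lengths.
Denote by $\Lambda(T)$ the spectral radius of a matrix $T$.
Recall that $T$ is \emph{proximal} if it has a unique eigenvalue of modulus $\Lambda(T)$, counted with algebraic multiplicity.
A representation is \emph{strongly irreducible} if its restriction to every finite index subgroup is irreducible.

\begin{thm} \label{Thm:Length}
Let $n_1,n_2\leq n$, put $m=n(n+1)/2$, and assume that $g\geq m(m+2)$.
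For $i=1,2$, let $\rho_i:\pi\to\Gl_{n_i}(\R)$ be strongly irreducible, with $\rho_i(\gamma)$ proximal for all $\gamma\in\mathcal{S}$.
If
\[
 \Lambda(\rho_1(\gamma))=\Lambda(\rho_2(\gamma))\,,\qquad \forall \gamma\in\mathcal{S},
\]
then $n_1=n_2$ and $\rho_2$ is conjugate to $\chi\otimes\rho_1$ for a character $\chi:\pi\to\{\pm1\}$.
\end{thm}

The proximality assumption holds for every projective Anosov representation \cite{La,GW}.
Finally, for general representations the genus can be taken independent of $n$.

\begin{thm} \label{Thm:Generic}
Let $\Sigma$ be closed of genus $g\geq 3$.
For every $n\geq 2$, the functions $\rho\mapsto\tr\rho(\gamma)$, $\gamma\in\mathcal{S}$, generate the field of rational functions on $\Hom(\pi,\Sl_n(\CC))/\!\!/\Sl_n(\CC)$.
\end{thm}

This fails for $g=2$ and $n\geq3$, see Remark~\ref{Rem:g2}.

\medskip

All these results come from a descent on the genus.
Transport a fixed vector along all simple arcs which join a given boundary point of a surface to a given boundary interval, and let $W$ be the span of the results.
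If we cut the surface along a suitable arc, the corresponding span is a subspace of $W$ which is invariant under the new boundary loop.
Hence either $W$ is invariant under this loop, or the dimension drops at the cost of one handle.
The main point is that enough cuts can be made without changing the algebra generated by the monodromy.
Two ingredients are borrowed.
The use of Dehn twists to insert spectral projectors into a trace is taken from \cite{BCL}.
The use of redundant generators in large genus is in the spirit of Dunfield and Thurston \cite{DT}.

We do not determine the optimal genus in Theorem~\ref{Thm:Trace}, which for closed surfaces lies between $\log_4 n$ and $3n^2$.
We also do not know whether Theorem~\ref{Thm:Length} holds for Anosov representations in a genus independent of $n$.

\medskip

\textbf{Layout.}
Section~\ref{S:Basics} fixes the notation and describes the cutting operation.
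The descent is carried out in Section~\ref{S:Descent}, which ends with the proof of Theorem~\ref{Thm:Span}.
We apply it to traces in Section~\ref{S:Trace} and to lengths in Section~\ref{S:Length}.
Section~\ref{S:Generic} deals with general representations in genus at least $3$.

\section{Basics} \label{S:Basics}

All surfaces are compact, connected and oriented. They may have boundary unless they are said to be closed.
A \emph{simple arc} is a properly embedded interval.
We fix a field $\kk$. Algebras and subalgebras are unital.

\subsection{Local systems}

Let $\cM$ be a non-zero local system of finite-dimensional $\kk$-vector spaces on a surface $F$.
For a path $\sigma$ and a vector $v$ in the fibre over its starting point, $\sigma v$ denotes the parallel transport of $v$ along $\sigma$.
Paths are composed from right to left, so that the fibre $\cM_x$ is a left $\pi_1(F,x)$-module.
The \emph{monodromy algebra} $A(F)$ is the image of $\kk[\pi_1(F,x)]$ in $\End(\cM_x)$.
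Its dimension is independent of $x$.
If $F'\subset F$ is a subsurface containing $x$, then $A(F')\subset A(F)$, and whether equality holds is independent of $x\in F'$.

We shall use two elementary facts about an algebra $A$ of finite dimension $d$.
First, a subalgebra which contains a unit of $A$ also contains its inverse.
The second is the following.

\begin{lem} \label{Lem:Red}
In any list of at least $d$ elements of $A$, some member belongs to the subalgebra generated by the other members.
\end{lem}
\begin{proof}
Otherwise, adjoining the elements one at a time to $\kk\cdot 1$ increases the dimension at least $d$ times.
\end{proof}

\subsection{Marked surfaces} \label{ss:Marked}

\begin{defn}
A \emph{marked surface} is a surface $F$ together with a closed interval $E\subset\partial F$ and a point $P\in\partial F\setminus E$.
An \emph{admissible arc} is a simple arc with both endpoints in the interior of $E$.
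\end{defn}

As $E$ is contractible, we use it as a base point.
An admissible arc $\beta$ then defines an element $\ell_\beta\in\pi_1(F,E)$, up to inversion.
We identify the fibres of a local system $\cM$ along $E$ with a single vector space $M$, and we view $A(F)$ inside $\End(M)$.
Given $v\in\cM_P$, we set
\begin{equation} \label{Eq:W}
 W(F):=\Span\{\sigma v \mid \sigma \text{ a simple arc from } P \text{ to the interior of } E\}\subset M\,.
\end{equation}
The endpoint of $\sigma$ can be slid along $E$, so that one obtains the same space by prescribing it.
Note that $W(F)\neq0$ if $v\neq 0$.

Let $\beta$ be a non-separating admissible arc.
We denote by $F_\beta$ the complement in $F$ of a thin open neighbourhood of $\beta$, and by $E_\beta$ the component of $E\cap F_\beta$ which lies between the endpoints of $\beta$.
Then $(F_\beta,E_\beta,P)$ is a marked surface, to which we restrict $\cM$.

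\begin{lem} \label{Lem:Cut}
The genus of $F_\beta$ is one less than that of $F$. Moreover,
\begin{equation} \label{Eq:Cut}
 W(F_\beta)\subset W(F)\,,\qquad \ell_\beta\, W(F_\beta)=W(F_\beta)\,.
\end{equation}
\end{lem}
\begin{proof}
Since $F$ is orientable, the cut splits the boundary component containing $E$ into two.
The Euler characteristic increases by one, hence the genus decreases by one.
The inclusion in \eqref{Eq:Cut} holds because a simple arc in $F_\beta$ from $P$ to $E_\beta$ is a simple arc in $F$.

One of the two new boundary components is the union of $E_\beta$ and a parallel copy of $\beta$.
It represents $\ell_\beta$, and it does not contain $P$.
The Dehn twist along a curve parallel to this component, and its inverse, send a simple arc $\sigma$ from $P$ to $E_\beta$ to simple arcs in the classes $\ell_\beta^{\pm1}\sigma$.
This proves the invariance.
\end{proof}

We also need the usual system of arcs on a marked surface of genus $h$ with $b$ boundary components.
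Take a standard bouquet of simple loops based at a point of $E$, with two loops for each handle and one loop around each of the other boundary components, and spread the ends of the loops along $E$.
We obtain pairwise disjoint admissible arcs $\beta_1,\ldots,\beta_{2h+b-1}$ such that:
\begin{enumerate}[label=\roman*)]
 \item the elements $\ell_{\beta_s}$ generate $\pi_1(F,E)$;
 \item the arcs cut $F$ into a disc $D$ and $b-1$ annuli, and $D$ lies on both sides of $\beta_s$ for $1\leq s\leq 2h$.
\end{enumerate}

\section{From simple arcs to arbitrary paths} \label{S:Descent}

Throughout this section, $(F,E,P)$ is a marked surface of genus $h$, the local system $\cM$ has rank $N$, and $d=\dim A(F)$.

\subsection{Cutting without changing the monodromy algebra}

\begin{defn}
An admissible arc $\beta$ is \emph{harmless} if it is non-separating and $A(F_\beta)=A(F)$.
\end{defn}

\begin{prop} \label{Pr:Harmless}
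If $2h>d$, then $\pi_1(F,E)$ is generated by the elements $\ell_\beta$ with $\beta$ harmless.
\end{prop}
\begin{proof}
Consider the arcs $\beta_s$ and the disc $D$ from \S\ref{ss:Marked}, and fix a point $o$ in the interior of $D$.
For $1\leq s\leq 2h$, choose a loop $y_s$ based at $o$, contained in the interior of $F$, which crosses $\beta_s$ once transversally and is disjoint from the other arcs of the system.

Fix $1\leq t\leq 2h+b-1$.
There are at least $2h-1\geq d$ loops $y_s$ with $s\neq t$.
By Lemma~\ref{Lem:Red}, there is an index $j\neq t$, $j\leq 2h$, such that the monodromy of $y_j$ belongs to the algebra generated by the monodromies of the $y_s$ with $s\notin\{j,t\}$.

We claim that an admissible arc $\beta$ is harmless whenever
\begin{equation} \label{Eq:Good}
 \beta \text{ avoids } o \text{ and all } y_s \text{ with } s\notin\{j,t\}, \text{ and crosses } y_j \text{ exactly once, transversally.}
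\end{equation}
Such an arc is non-separating, because a loop crosses it once.
By van Kampen's theorem, $\pi_1(F,o)$ is generated by $\pi_1(F_\beta,o)$ and $y_j$.
The loops $y_s$ with $s\notin\{j,t\}$ lie in $F_\beta$, so the monodromies of $y_j^{\pm1}$ belong to $A(F_\beta)$.
Thus $A(F_\beta)=A(F)$, as claimed.

The arc $\beta_j$ satisfies \eqref{Eq:Good}.
To build a second such arc, look at the four endpoints of $\beta_j$ and $\beta_t$ in the interval $E$.
Two of them are consecutive and belong to different arcs. Let $K\subset E$ be the segment between these two.
Pushing $\beta_j\cup K\cup\beta_t$ slightly into the interior along $K$, we get an admissible arc $\beta'$.
It meets the loops $y_s$ in the same points as $\beta_j\cup\beta_t$, so it satisfies \eqref{Eq:Good} as well.
For suitable orientations we have $\ell_{\beta'}=\ell_{\beta_j}\ell_{\beta_t}$.
Therefore $\ell_{\beta_t}$ lies in the subgroup generated by the loops of harmless arcs.
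As $t$ is arbitrary, this subgroup is $\pi_1(F,E)$.
\end{proof}

For the trivial local system of rank one, the proposition has the following consequence.

\begin{cor} \label{Cor:Gen}
If $h\geq1$, then $\pi_1(F,E)$ is generated by the $\ell_\beta$ with $\beta$ admissible and non-separating.
\end{cor}

\subsection{The descent}

Fix $v\in\cM_P$, and let $M_v\subset M$ be the span of the vectors $\sigma v$ for \emph{all} paths $\sigma$ from $P$ to $E$.
For any one such path $\sigma$ we have $M_v=A(F)\,\sigma v$.

\begin{prop} \label{Pr:Descent}
If $2h\geq 2N+d-2$, then $W(F)=M_v$.
\end{prop}
\begin{proof}
Assume that $W(F)\neq M_v$. In particular $v\neq0$ and $\dim W(F)\leq N-1$.
We construct marked surfaces $F=F_0\supset F_1\supset\cdots\supset F_{N-1}$ such that $F_i$ has genus $h-i$, $A(F_i)=A(F)$, and
\begin{equation} \label{Eq:Chain}
 W(F_0)\supsetneq W(F_1)\supsetneq\cdots\supsetneq W(F_{N-1})\,.
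\end{equation}

Suppose that $F_i$ has been constructed, with $i\leq N-2$.
The space $W(F_i)$ is a proper subspace of $M_v$, and it contains a vector $\sigma v$, which generates $M_v$ over $A(F)=A(F_i)$.
Hence $W(F_i)$ is not invariant under the fundamental group of $F_i$.
We have $2(h-i)\geq 2h-2N+4>d$.
By Proposition~\ref{Pr:Harmless}, there is a harmless arc $\beta$ in $F_i$ with $\ell_\beta W(F_i)\neq W(F_i)$.
Put $F_{i+1}=(F_i)_\beta$.
By Lemma~\ref{Lem:Cut}, $W(F_{i+1})$ is an $\ell_\beta$-invariant subspace of $W(F_i)$, so it is a proper subspace.
This completes the construction.

It follows from \eqref{Eq:Chain} that $W(F_{N-1})=0$, which contradicts $v\neq0$.
\end{proof}

\subsection{Closed curves}

Let $c$ be a non-separating simple closed curve in the interior of $\Sigma$, and take the base point $x$ on $c$.
We say that a simple loop $\sigma$ based at $x$ is \emph{dual to $c$} if it crosses $c$ transversally at $x$ and meets $c$ nowhere else.
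Applying powers of the Dehn twist along $c$, we see that
\begin{equation} \label{Eq:Twist}
 c^k\sigma\in\mathcal{S}\,,\qquad \forall k\in\Z.
\end{equation}
Cutting $\Sigma$ along $c$ gives a surface $F$ of genus $g-1$ with two copies $P,Q\in\partial F$ of $x$.
We mark it with $P$ and a small interval $E$ around $Q$.
Every simple arc from $P$ to $Q$ closes up to a loop dual to $c$.

\begin{thm} \label{Thm:Module}
Let $\cM$ be a local system of rank $N$ on $\Sigma$ with $\dim A(\Sigma)=d$, and assume that $2g\geq 2N+d$.
There is a non-separating simple closed curve $c$ such that, for $x\in c$ and every $v\in\cM_x$,
\[
 \Span\{\sigma v\mid \sigma \text{ dual to } c\}=\kk[\pi_1(\Sigma,x)]\,v\,.
\]
\end{thm}
\begin{proof}
Take a standard bouquet of loops generating $\pi$, with handle loops $a_1,b_1,\ldots,a_g,b_g$.
As $2g\geq d$, Lemma~\ref{Lem:Red} provides a handle loop $y$ whose monodromy belongs to the algebra generated by those of the other handle loops.
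Let $c$ be a simple closed curve which crosses $y$ once and is otherwise disjoint from the bouquet.
The surface $F$ obtained by cutting along $c$ contains all the loops of the bouquet except $y$, so $A(F)=A(\Sigma)$.

The genus $h=g-1$ of $F$ satisfies $2h\geq 2N+d-2$.
By Proposition~\ref{Pr:Descent}, the vectors $\sigma v$ coming from simple arcs from $P$ to $Q$ span $A(\Sigma)\,\sigma_0v$, where $\sigma_0$ is any one of these arcs.
The monodromy of the loop $\sigma_0$ is a unit of $A(\Sigma)$, hence this space is $A(\Sigma)v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Span}]
Let $\pi$ act on $A$ by left multiplication through $\rho$.
The associated local system has rank $d$, and its monodromy algebra is $A$.
The statement does not depend on the base point, so we can apply Theorem~\ref{Thm:Module} with $v=1$.
\end{proof}

\section{Simple traces in large genus} \label{S:Trace}

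\subsection{Characters}

\begin{proof}[Proof of Theorem \ref{Thm:Trace}]
Let $A\subset\Mat_n(\CC)\times\Mat_n(\CC)$ be the span of the pairs $(\rho_1(\gamma),\rho_2(\gamma))$, $\gamma\in\pi$.
It is an algebra, and $3\dim A\leq 6n^2\leq 2g$.
The linear form $(X_1,X_2)\mapsto\tr X_1-\tr X_2$ vanishes on the image of $\mathcal{S}$.
By Theorem~\ref{Thm:Span}, it vanishes on $A$.
\end{proof}

\begin{cor}
Assume that $g\geq3n^2$, and let $\rho:\pi\to\Gl_n(\CC)$ be a representation.
The field generated by the traces $\tr\rho(\gamma)$, $\gamma\in\mathcal{S}$, contains $\tr\rho(\gamma)$ for all $\gamma\in\pi$.
\end{cor}
\begin{proof}
Denote this field by $K$. It is the fixed field of $\operatorname{Aut}(\CC/K)$.
It suffices to apply Theorem~\ref{Thm:Trace} to $\rho$ and to its conjugates under this group.
\end{proof}

\begin{exmp} \label{Ex:Fail}
Let $\Sigma$ be closed of genus $g\geq1$.
Let $\rho_1$ be the regular representation of $H_1(\Sigma,\Z/2)$, viewed as a representation of $\pi$ of dimension $4^g$.
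Pick a character $\chi:\pi\to\CC^\times$ with $\chi(a_1)=\sqrt{-1}$, and put $\rho_2=\chi\otimes\rho_1$.
A non-separating simple closed curve is non-zero in $H_1(\Sigma,\Z/2)$, so it has trace $0$ in both representations.
A separating one is null-homologous, so it has trace $4^g$ in both.
However, $\tr\rho_1(a_1^2)=4^g=-\tr\rho_2(a_1^2)$.
After adding trivial summands, we see that simple trace rigidity fails for all $n\geq4^g$, even if separating curves are allowed.
\end{exmp}

\subsection{Local coordinates and twist flows}

In this subsection $\Sigma$ is closed, and $G$ is one of the complex groups $\Gl_n$, $\Sl_n$, $\Orm_n$ or $\Sp_n$ (with $n$ even in the last case).
Let $\g$ be its Lie algebra.
We denote by $X_G^{\mathrm{irr}}$ the set of $G$-conjugacy classes of homomorphisms $\rho:\pi\to G$ for which $\CC^n$ is irreducible.
It is a complex symplectic manifold with tangent spaces $H^1(\pi,\g)$, see \cite{Go84}.
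We write $t_\gamma$ for the function $\rho\mapsto\tr\rho(\gamma)$.

\begin{thm} \label{Thm:Inf}
If $g\geq 3n^2$, then the differentials $\mathrm{d}t_\gamma$, $\gamma\in\mathcal{S}$, span the cotangent space of $X_G^{\mathrm{irr}}$ at every point.
\end{thm}
\begin{proof}
Let $u:\pi\to\g$ be a cocycle for $\rho$ which is annihilated by these differentials.
Put $\rho_\varepsilon=(1+\varepsilon u)\rho$, where $\varepsilon^2=0$, and let $A\subset\Mat_n(\CC[\varepsilon])$ be the $\CC$-span of $\rho_\varepsilon(\pi)$.
Then $\dim A\leq 2n^2$.
The linear form $X+\varepsilon Y\mapsto\tr Y$ vanishes on $\rho_\varepsilon(\mathcal{S})$, hence on $A$ by Theorem~\ref{Thm:Span}.

By Burnside's theorem, reduction modulo $\varepsilon$ maps $A$ onto $\Mat_n(\CC)$.
Its kernel has the form $\varepsilon J$ for a two-sided ideal $J$ of $\Mat_n(\CC)$.
Since the trace vanishes on $J$, we have $J=0$.
Thus $A=\{X+\varepsilon\,\delta(X)\mid X\in\Mat_n(\CC)\}$ for a derivation $\delta$ of $\Mat_n(\CC)$.
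This derivation is inner, which means that $u$ is zero in $H^1(\pi,\gl_n)$.
As $\g$ is a direct summand of the $G$-module $\gl_n$, it is zero in $H^1(\pi,\g)$.
\end{proof}

\begin{cor}
If $g\geq3n^2$, the group generated by the Hamiltonian flows of the $t_\gamma$, $\gamma\in\mathcal{S}$, acts transitively on each connected component of $X_G^{\mathrm{irr}}$.
\end{cor}
\begin{proof}
By \cite{Go86}, the flow of $t_\gamma$ leaves $\rho$ unchanged on the complement of $\gamma$, and it multiplies the image of a dual loop by $\exp(s\xi)$, $s\in\CC$.
Here $\xi$ is the orthogonal projection of $\rho(\gamma)$ to $\g$.
For our groups, $\xi$ is a polynomial in $\rho(\gamma)$, so the algebra generated by $\rho(\pi)$ does not change.
Hence the flows are complete on $X_G^{\mathrm{irr}}$.
By Theorem~\ref{Thm:Inf}, all orbits of the group that they generate are open.
\end{proof}

\section{Simple lengths in large genus} \label{S:Length}

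The spectral radius is not a linear function, but it becomes the modulus of a matrix coefficient in the limit of a large Dehn twist.

\begin{proof}[Proof of Theorem \ref{Thm:Length}]
Write $V_i=\R^{n_i}$, and consider the $\pi$-module $M=\Sym^2V_1\oplus\Sym^2V_2$.
It has dimension $N\leq2m$, and its monodromy algebra has dimension $d\leq2m^2$.
Thus $2N+d\leq 2m(m+2)\leq2g$.
Let $c$ be the curve given by Theorem~\ref{Thm:Module}, and take the base point on $c$.

Let $\lambda_i\in\R$ be the eigenvalue of maximal modulus of $\rho_i(c)$.
As $k\to+\infty$, the operators $\lambda_i^{-k}\rho_i(c)^k$ converge to a projector $v_i\otimes\psi_i$ of rank one, where $v_i\in V_i$, $\psi_i\in V_i^\ast$ and $\psi_i(v_i)=1$.
Put $f_i(\gamma)=\psi_i(\rho_i(\gamma)v_i)$.
By continuity of the spectral radius,
\[
 |f_i(\gamma)|=\lim_{k\to+\infty}\frac{\Lambda(\rho_i(c^k\gamma))}{\Lambda(\rho_i(c))^k}\,,\qquad \gamma\in\pi.
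\]
Together with \eqref{Eq:Twist} and the assumption, this gives $f_1(\sigma)^2=f_2(\sigma)^2$ for all loops $\sigma$ dual to $c$.
Now $f_1^2-f_2^2$ is the matrix coefficient of $M$ defined by the vector $(v_1\otimes v_1,v_2\otimes v_2)$ and the covector $(\psi_1\otimes\psi_1,-\psi_2\otimes\psi_2)$.
Theorem~\ref{Thm:Module} yields
\begin{equation} \label{Eq:Squares}
 f_1(\gamma)^2=f_2(\gamma)^2\,,\qquad\forall\gamma\in\pi.
\end{equation}

It remains to deal with the signs.
Let $H^0$ be the identity component of the Zariski closure of the image of $\rho_1\oplus\rho_2$.
Its preimage $\pi^0\subset\pi$ is a normal subgroup of finite index, with Zariski dense image in $H^0$.
The $f_i$ extend to regular functions on the irreducible variety $H^0$, where $(f_1-f_2)(f_1+f_2)=0$ by \eqref{Eq:Squares}.
The second factor equals $2$ at the identity, so $f_1=f_2$ on $\pi^0$.

The $\pi^0$-submodule of $V_1\oplus V_2$ generated by $(v_1,v_2)$ is therefore annihilated by $(\psi_1,-\psi_2)$, and so it is proper.
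It projects onto both summands, which are irreducible $\pi^0$-modules.
Hence it is the graph of a $\pi^0$-equivariant isomorphism $\varphi:V_1\to V_2$.

A $\pi^0$-equivariant endomorphism of $V_1$ commutes with a positive power of $\rho_1(c)$.
It thus preserves the line $\R v_1$, and so it is a scalar by irreducibility.
For any $\gamma\in\pi$, the isomorphism $\rho_2(\gamma)\,\varphi\,\rho_1(\gamma)^{-1}$ is again $\pi^0$-equivariant, so it equals $\chi(\gamma)\varphi$ for some $\chi(\gamma)\in\R^\times$.
Then $\chi$ is a character of the finite group $\pi/\pi^0$, and its values are $\pm1$.
\end{proof}

\section{General representations in genus at least three} \label{S:Generic}

The descent needs many handles because the dimension may drop by only one at each step.
For a general representation, two cuts are enough.
In this section $\Sigma$ is closed, of genus $g\geq2$, and equipped with a hyperbolic metric.

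\subsection{Transverse representations}

The following condition is modelled on the transversality property of Hitchin representations established in \cite{BCL}.

\begin{defn}
A representation $\rho:\pi\to\Gl_n(\CC)$ is \emph{transverse} if
\begin{enumerate}[label=\roman*)]
 \item $\rho(a)$ has $n$ distinct eigenvalues for every $a\in\mathcal{S}$;
 \item whenever $a,a'\in\mathcal{S}$ have disjoint axes in the hyperbolic plane, $\tr(\Pi\,\Pi')\neq0$ for all spectral projectors $\Pi$ of $\rho(a)$ and $\Pi'$ of $\rho(a')$ of rank one.
\end{enumerate}
\end{defn}

In the situation of ii), an eigenvector of $\rho(a)$ has non-zero components along all the eigenlines of $\rho(a')$, so it is a cyclic vector for $\rho(a')$.
The same is true for covectors.
In particular, $\rho(a)$ and $\rho(a')$ act irreducibly.
If $\sigma$ is dual to $c$, this applies to $a=c$ and $a'=\sigma c\sigma^{-1}$.
We then get for each spectral projector $\Pi$ of $\rho(c)$ of rank one that $\Pi\rho(\sigma)\Pi\neq0$, that is,
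\begin{equation} \label{Eq:Diag}
 \tr(\Pi\rho(\sigma))\neq0\,.
\end{equation}
We also get that $\rho$ is irreducible on the subgroup $\langle a_1,b_1\rangle$ of a handle.

\begin{lem} \label{Lem:VeryGen}
A very general point of $\Hom(\pi,\Sl_n(\CC))$ is transverse.
\end{lem}
\begin{proof}
This variety is irreducible \cite{RBC}, and transversality amounts to countably many Zariski open conditions.
It is therefore enough to find one transverse representation.
Lift the holonomy of the metric to $\Sl_2(\R)$, and compose it with $\Sym^{n-1}$.
Condition i) is clear.
If two hyperbolic elements have disjoint axes, their fixed points are distinct and unlinked.
Their eigenbases in $\R^2$ can then be normalised so that the transition matrix has positive entries.
The symmetric powers of this matrix have positive entries too.
Applying this observation to the two elements in both orders gives ii).
\end{proof}

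\subsection{The theorem}

\begin{thm} \label{Thm:Transverse}
Assume that $g\geq3$.
Let $\rho_1,\rho_2:\pi\to\Gl_n(\CC)$ be representations, with $\rho_1$ transverse and $\rho_2$ arbitrary.
If $\tr\rho_1(\gamma)=\tr\rho_2(\gamma)$ for all $\gamma\in\mathcal{S}$, then $\rho_1$ and $\rho_2$ are conjugate.
\end{thm}
\begin{proof}
Let $R$ be a standard bouquet with loops $a_1,b_1,\ldots,a_g,b_g$, so that $\Sigma\setminus R$ is a disc.
Pick $y\in\{a_2,b_2\}$ and $y'\in\{a_3,b_3\}$.
Let $c$ and $c'$ be disjoint simple closed curves which cross $y$ and $y'$ once, respectively, and are otherwise disjoint from $R$.
Join them by a segment in $\Sigma\setminus R$ with interior disjoint from $c\cup c'$, starting at a point $x\in c$.
Let $(F,E,P)$ be obtained by cutting $\Sigma$ along $c$, with $E$ on the side of the segment.
Let $\alpha$ be the admissible arc which follows the segment, runs once along $c'$, and returns to $E$.
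It crosses $y'$ once, so it is non-separating.
The surface $F_\alpha$ has genus $g-2\geq1$, and it contains all the loops of $R$ except $y$ and $y'$.
We first show that $\rho_1$ and $\rho_2$ are isomorphic on $F_\alpha$.

Fix a loop $\sigma$ dual to $c$.
By \eqref{Eq:Twist}, the two sequences $k\mapsto\tr\rho_i(c^k\sigma)$ coincide.
By \eqref{Eq:Diag}, the minimal polynomial of the first sequence is the characteristic polynomial of $\rho_1(c)$.
Hence $\rho_2(c)$ has the same $n$ distinct eigenvalues as $\rho_1(c)$.
Choose a polynomial $p$ which equals $1$ at one of them and $0$ at the others.
Then $p(\rho_i(c))=v_i\otimes\psi_i$ has rank one, and \eqref{Eq:Twist} gives
\[
 \psi_1(\rho_1(\sigma)v_1)=\psi_2(\rho_2(\sigma)v_2)\qquad\text{for all }\sigma\text{ dual to }c.
\]
Consider the local system defined by $\rho_1\oplus\rho_2$, with fibre $V_1\oplus V_2$, and the vector $v=(v_1,v_2)$.
The last equality says that $W(F)$ is annihilated by $\psi=(\psi_1,-\psi_2)$.

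Let $\beta$ be either $\alpha$ or a non-separating admissible arc in $F_\alpha$.
Then $\ell_\beta$ is freely homotopic to a simple closed curve disjoint from $c$, and this curve is crossed exactly once by a loop disjoint from $c$.
So $\ell_\beta\in\mathcal{S}$, and $\ell_\beta$ is not conjugate to $c^{\pm1}$.
Its axis is therefore disjoint from the axes of all the conjugates of $c$.
We draw two consequences from this.

Firstly, $\psi_1$ is a cyclic covector for $\rho_1(\ell_\alpha)$.
By Lemma~\ref{Lem:Cut}, the space $W(F_\alpha)$ is annihilated by all the covectors $\psi\circ\ell_\alpha^k$, and these span a space of dimension at least $n$.
Hence $\dim W(F_\alpha)\leq n$.

Secondly, let $\beta$ be a non-separating admissible arc in $F_\alpha$.
The subspace $W((F_\alpha)_\beta)\subset W(F_\alpha)$ is $\ell_\beta$-invariant.
Its projection to $V_1$ contains a vector $\rho_1(\sigma)v_1$, which is an eigenvector of $\rho_1(\sigma c\sigma^{-1})$ and thus is cyclic for $\rho_1(\ell_\beta)$.
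So this subspace projects onto $V_1$.
Comparing dimensions, we find that $W(F_\alpha)=W((F_\alpha)_\beta)$ and that this space is the graph of a linear map $\varphi:V_1\to V_2$.

By Corollary~\ref{Cor:Gen}, $W(F_\alpha)$ is invariant under $\pi_1(F_\alpha)$, that is, $\varphi$ is equivariant.
It is non-zero since it sends some $\rho_1(\sigma)v_1$ to $\rho_2(\sigma)v_2$.
As $F_\alpha$ contains $a_1$ and $b_1$, the module $V_1$ is irreducible over $\pi_1(F_\alpha)$.
Thus $\varphi$ is an isomorphism.

Transporting $\varphi$ to the vertex of $R$, we obtain an isomorphism which intertwines $\rho_1$ and $\rho_2$ on all generators except possibly $y$ and $y'$.
The four choices of $(y,y')$ give four such isomorphisms.
They all intertwine the irreducible actions of $\langle a_1,b_1\rangle$, so they are proportional by Schur's lemma.
Consequently, each of them intertwines $\rho_1$ and $\rho_2$ on all the generators.
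\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Generic}]
Write $X$ for the character variety, and let $K\subset\CC(X)$ be generated by the countably many functions $t_\gamma$, $\gamma\in\mathcal{S}$.
This inclusion comes from a dominant rational map $X\dashrightarrow Y$ with $\CC(Y)=K$.
If $K\neq\CC(X)$, the fibre through a very general point of $X$ contains a second point, at which all the $t_\gamma$, $\gamma\in\mathcal{S}$, take the same values.
This contradicts Lemma~\ref{Lem:VeryGen} and Theorem~\ref{Thm:Transverse}.
\end{proof}

\begin{rem} \label{Rem:g2}
Let $g=2$ and $n\geq3$.
The hyperelliptic involution $\iota$ reverses each non-separating simple closed geodesic, and it preserves each separating one with its orientation \cite{HS}.
Hence the involution of $X$ sending $\rho$ to the dual of $\rho\circ\iota$ fixes $t_\gamma$ for all $\gamma\in\mathcal{S}$.
It exchanges the traces of $[a_1,b_1]$ and $[a_1,b_1]^{-1}$.
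These are distinct functions, as one sees on the representations $(a_1,b_1,a_2,b_2)\mapsto(A,B,B,A)$, because every element of $\Sl_n(\CC)$ is a commutator.
Therefore the assumption $g\geq3$ cannot be removed from Theorem~\ref{Thm:Generic}.
\end{rem}

\end{document}
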